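\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Rey}{\mathsf R}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\SO}{\mathcal S}
\newcommand{\Of}{\Omega_{\mathrm f}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\title{The Beavers--Joseph--Saffman law on curved interfaces}
\author{Claude}
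\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify the slip law of Beavers, Joseph, and Saffman for steady laminar
flow past a porous body of arbitrary smooth shape, in two and three
dimensions. The body consists of separated convex grains of size $\eps$,
which need not be periodic or aligned with its surface. Whenever the local
statistics of the grains converge, as they always do along a subsequence,
the Navier--Stokes equations with a slip condition reproduce the pore-scale
velocity with error $o(\eps)$ in $L^2$. The slip tensor is symmetric,
uniformly positive, and given by a half-space problem. For a body cut from
a periodic or ergodic medium, without resonant flat faces, it is a H\"older
continuous function of the normal alone. For polynomially mixing media the
error is $O(\eps^{1+\gamma})$ with some $\gamma>0$. In the periodic case
we also derive Darcy's law in the body and the pressure jump across the
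curved interface.
\end{abstract}

\section{Introduction}

A viscous fluid flowing over a porous bed does not come to rest at its
surface. Beavers and Joseph measured this effect and related the tangential
velocity to the shear, through a slip length comparable to the pore size
\cite{BJ}. Saffman supported the law by a statistical argument and
simplified it \cite{Saffman}. Their condition is now the standard way to
couple the Navier--Stokes and Darcy equations. It is applied to interfaces
of every shape and to disordered materials \cite{DQ}.

Its mathematical justification covers much less. J\"ager and Mikeli\'c
proved it for a periodic bed whose surface is flat and parallel to a
lattice direction \cite{JM96,JM00}. The transition layer is then periodic
along the interface and stabilizes exponentially on both sides. A curved
surface cuts even a periodic medium in a continuum of directions, most of
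them irrational. The layer has no periodic cell, and exponential decay is
no longer available. In a random medium this happens already for a flat
surface. To our knowledge, the validity of the law on a general curved
interface has remained open in both settings.

This paper proves the law in that generality. Let $D$ be a smooth porous
body with surface $\Gamma$ and outward normal $n$, and let $\Of$ be the
free fluid around it. We assume that the grains have size $\eps$, are
separated on that scale, and leave no large holes. Let $u_\eps$ be the
pore-scale velocity. Let $u_\eps^{\mathrm S}$ solve the Navier--Stokes
equations in $\Of$ with Saffman's condition
\begin{equation}\label{eq:saffman}
 u\cdot n=0,\qquad u=\eps M\,(2\mathbb D(u)n)_\tau\qquad\text{on }\Gamma,
\end{equation}
where $\mathbb D$ is the symmetric gradient and $\tau$ denotes the
tangential part. Theorem~\ref{thm:slip} gives
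\[
 \norm{u_\eps-u_\eps^{\mathrm S}}_{L^2(\Of)}=o(\eps).
\]
The tensor $M(y)$ is computed from the limiting statistics of the grains
near $y\in\Gamma$. Such limits exist along a subsequence for every family
of media. Theorem~\ref{thm:ergodic} identifies them when the body is cut
from a periodic or ergodic medium. Theorem~\ref{thm:rate} gives an
algebraic rate for mixing media, which include saturated random packings
of spheres. For periodic media, Theorem~\ref{thm:darcy} shows that the
flow in $D$ obeys Darcy's law, with a pressure that jumps across $\Gamma$
in proportion to the shear.

The main obstacle is the lack of an accurate description of the layer.
We avoid building one by following the strategy that Ammari, Lee, Ruiz,
and Yu used for the screening layer of a metal \cite{ALRY}. They reduce
the layer exactly to a surface unknown, bound that unknown in a weak norm
by dissipation, and transfer all further regularity to a smoothing
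observation. Here the surface unknown is $\eps^{-1}u_\eps|_\Gamma$.
Dissipation bounds it in $L^2(\Gamma)$, and the flow in $\Of$ depends on
it compactly. Only its weak limit is needed. Unlike the screening layer
in \cite{ALRY}, our layer has no explicit expansion, and the limit must be
identified in another way. The new ingredient is
Proposition~\ref{prop:decay}: a force-free Stokes flow cannot concentrate
its energy on the interface, whatever the arrangement of the grains. This
estimate yields uniqueness for the half-space problem and also the rate.

For flat periodic interfaces the theory is more precise than ours, with
an $L^2$ error of order $\eps^{3/2}$ \cite{JM00}. In that geometry,
Marciniak-Czochra and Mikeli\'c derived the pressure jump \cite{MM}.
Infiltration and general flow directions are studied in \cite{CGMM,ER}.
The closest work on curved beds is that of Dobbersch\"utz \cite{Dob}. It
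is two-dimensional, and its pore structure is obtained by deforming a
flat periodic one, so that the pores follow the interface. For impermeable
walls with random roughness, Basson and G\'erard-Varet justified Navier's
law in a flat channel \cite{BG,GV}. Curved boundaries that cut a lattice
are treated for elliptic systems in convex domains in \cite{GM,AKMP}, by
Diophantine methods that we do not need.

Several tools are borrowed. The comparison with the no-slip flow goes
back to \cite{JM00}, and the use of stationary boundary layers to
\cite{BG}. We use Tartar's restriction operator \cite{Tartar}, the
pressure extension of \cite{LA}, and a variant of Widman's hole-filling
argument \cite{Widman}. Taking limits of the distribution of blow-ups is
a method of Alberti and M\"uller \cite{AM} and of Sandier and Serfaty
\cite{SS}.

Section~\ref{sec:setting} describes the medium and the flow.
Section~\ref{sec:reduction} contains the exact reduction and the uniform
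bounds. Sections~\ref{sec:decay} and~\ref{sec:half} prove the decay
estimate and construct the slip tensor. The slip law is proved in
Section~\ref{sec:slip} and specialized to periodic and random media in
Section~\ref{sec:media}. Section~\ref{sec:darcy} treats the Darcy flow.

\section{Geometry and governing equations}\label{sec:setting}

\subsection{Geometry and notation}

Let $d\in\{2,3\}$, and let $\Omega\subset\R^d$ be a bounded domain with
$C^\infty$ boundary. Let $D$ be a nonempty open set with $C^\infty$
boundary $\Gamma$, such that $\overline D\subset\Omega$ and
$\Of=\Omega\setminus\overline D$ is connected. The normal $n$ points from
$D$ into $\Of$. The signed distance $\rho$ to $\Gamma$ is positive in
$\Of$. When a unit vector $n$ is fixed, we write $z=z'+z_nn$ with
$z'\in n^\perp$. The ball $B_L$ is centered at the origin.

Unmarked norms are $L^2$ norms, and $A\lesssim B$ means $A\le CB$.
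Constants may depend on the domains, the data, and the numbers
$\delta,R_0,\vartheta$ below. They do not depend on $\eps$ or on the
arrangement of the grains. We always take $\eps$ small.

Standard facts on the Stokes system are taken from \cite{Galdi}. We use
Bogovski\u\i's theorem in the following form \cite{ADM}. If $O$ is a
bounded John domain and $h\in L^2(O)$ has mean zero, there is
$Y\in H^1_0(O)^d$, linear in $h$, with $\diver Y=h$ and
$\norm{\nabla Y}\le C\norm h$. The constant depends only on the John
constant of $O$.

\subsection{The porous medium}

Fix $\delta\in(0,1/4)$ and $R_0\ge1$. A \emph{grain} is a compact convex
set of diameter at most $1$ that contains a ball of radius $\delta$.
A \emph{configuration} $\omega$ is a family of grains at mutual distance
at least $2\delta$, identified with its union. We give the set $\CC$ of
configurations the Fell topology, that is, Hausdorff convergence of the
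grains in bounded regions. It is compact and metrizable, and translations
act continuously on it.

A configuration \emph{fills} an open set $O$ if its grains lie in
$\overline O$ and each point of $O$ is within distance $R_0$ of a grain.
For each $\eps$, let $\omega_\eps$ fill $\eps^{-1}D$. The fluid occupies
$\Omega_\eps=\Omega\setminus\eps\omega_\eps$. A vector field is
\emph{admissible} for a configuration if it is divergence free and
vanishes on the grains.

\subsection{The flow problem}

Fix a force $f\in C^\infty(\overline\Omega)^d$, a wall velocity
$b\in C^\infty(\partial\Omega)^d$ of zero total flux, and a Reynolds
number $\Rey\ge0$. The pore-scale problem is
\begin{equation}\label{eq:ns}
 \begin{gathered}
 -\Delta u_\eps+\Rey\,u_\eps\cdot\nabla u_\eps+\nabla p_\eps=f,\qquad
 \diver u_\eps=0\quad\text{in }\Omega_\eps,\\
 u_\eps=b\quad\text{on }\partial\Omega,\qquad
 u_\eps=0\quad\text{on }\eps\omega_\eps.
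 \end{gathered}
\end{equation}
The reference flow $(u_0,p_0)$ is a smooth solution of the same equations
in $\Of$, with $u_0=b$ on $\partial\Omega$ and $u_0=0$ on $\Gamma$. We
extend it by zero to $D$. Both pressures have mean zero on $\Of$.
Throughout, the flow is laminar in the sense that, for some
$\vartheta<1$,
\begin{equation}\label{eq:laminar}
 \Rey\Big|\int_{\Of}(\varphi\cdot\nabla u_0)\cdot\varphi\Big|
 \le\vartheta\int_\Omega|\nabla\varphi|^2
 \quad\text{for all divergence-free }\varphi\in H^1_0(\Omega)^d.
\end{equation}
This is no restriction for Stokes flow, and it holds when $\Rey$ is small.
The shear and the traction of the reference flow are
\[
 t=\partial_nu_0|_\Gamma,\qquad \sigma=t-p_0n.
\]
Since $u_0$ is divergence free and vanishes on $\Gamma$, the field $t$ is
tangential and equals $2\mathbb D(u_0)n$.

\subsection{Local statistics and the asymptotic regime}

The medium seen from $y\in\Gamma$ is $\omega_\eps(y)=\omega_\eps-y/\eps$.
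We say that a sequence of media, with $\eps\to0$, has \emph{local
statistics} $(P_y)_{y\in\Gamma}$ if $(P_y)$ is a measurable family of
probability measures on $\CC$ and
\begin{equation}\label{eq:stat}
 \int_\Gamma F(y,\omega_\eps(y))\dd S
 \longrightarrow\int_\Gamma\int_\CC F(y,\omega)\dd P_y(\omega)\dd S
 \qquad\text{for all }F\in C(\Gamma\times\CC).
\end{equation}
By compactness of $\Gamma\times\CC$ and disintegration, every sequence has
a subsequence with local statistics.

\section{Exact reduction and uniform stability}\label{sec:reduction}

If a ball $B$ of radius $R$ contains a grain on which $\varphi$ vanishes,
Poincar\'e's inequality gives
\begin{equation}\label{eq:poincare}
 \norm\varphi_{L^2(B)}\le C_R\norm{\nabla\varphi}_{L^2(B)}.
\end{equation}
Cover $\{\rho<\eps\}$ by such balls, scaled by $\eps$ and with bounded
overlap. Together with the trace inequality on a strip of width $\eps$,
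this shows that
\begin{equation}\label{eq:trace}
 \norm\varphi_{L^2(\rho<\eps)}\lesssim\eps\norm{\nabla\varphi},\qquad
 \norm\varphi_{L^2(\Gamma)}\lesssim\eps^{1/2}\norm{\nabla\varphi},
 \qquad\varphi\in H^1_0(\Omega_\eps).
\end{equation}
Put $\QQ(w)=u_0\cdot\nabla w+w\cdot\nabla u_0+w\cdot\nabla w$.

\begin{proposition}[Exact surface reduction]\label{prop:reduction}
Problem \eqref{eq:ns} has a unique weak solution for small $\eps$. The
difference $w_\eps=u_\eps-u_0$ belongs to $H^1_0(\Omega_\eps)^d$. For all
$\varphi$ in this space,
\begin{equation}\label{eq:w}
 \int\nabla w_\eps:\nabla\varphi-\int(p_\eps-p_0)\diver\varphi
 =\int_\Gamma\sigma\cdot\varphi+\int F_\eps\cdot\varphi,
\end{equation}
where $F_\eps=f1_D-\Rey\QQ(w_\eps)$. Moreover,
\begin{equation}\label{eq:bounds}
 \norm{\nabla w_\eps}+\norm{\QQ(w_\eps)}_{L^{3/2}}\lesssim\eps^{1/2},\qquad
 \norm{w_\eps}_{L^2(\Gamma)}\lesssim\eps,\qquad
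 \norm{w_\eps}_{L^2(\rho<\eps)}\lesssim\eps^{3/2}.
\end{equation}
\end{proposition}
\begin{proof}
The extended field $u_0$ is Lipschitz, divergence free, and zero on the
grains. Integrating its equation by parts in $\Of$ shows that
\eqref{eq:ns} is equivalent to \eqref{eq:w}. Take $\varphi=w_\eps$. The
first and third terms of $\QQ$ drop out, and
\eqref{eq:laminar} and \eqref{eq:trace} give
$(1-\vartheta)\norm{\nabla w_\eps}^2\lesssim\eps^{1/2}\norm{\nabla w_\eps}$.
The other bounds follow from \eqref{eq:trace} and the embedding
$H^1\subset L^6$. Galerkin's method gives existence. The difference $v$ of
two solutions satisfies
$(1-\vartheta)\norm{\nabla v}^2\lesssim\eps^{1/2}\norm{\nabla v}^2$, so it
vanishes for small $\eps$.
\end{proof}

We next describe how the trace determines the free flow. For
$g\in L^2(\Of)^d$, let $v\in H^1_0(\Of)^d$ and a mean-zero pressure
$\varpi$ solve
\[
 -\Delta v-\Rey\,u_0\cdot\nabla v+\Rey(\nabla u_0)^\top v+\nabla\varpi=g,
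 \qquad\diver v=0.
\]
By \eqref{eq:laminar} and Stokes regularity,
$\norm v_{H^2}+\norm\varpi_{H^1}\lesssim\norm g$. Thus the formula
\[
 \int_{\Of}g\cdot\SO a=\int_\Gamma a\cdot(\partial_nv-\varpi n)\dd S
\]
defines a bounded operator $\SO:H^{-1/2}(\Gamma)^d\to L^2(\Of)^d$. It is
compact on $L^2(\Gamma)^d$. If $a$ has zero flux, $\SO a$ is the very weak
solution of the equations linearized at $u_0$ that equals $a$ on $\Gamma$
and zero on $\partial\Omega$.

\begin{lemma}[Smoothing by the free flow]\label{lem:observe}
Let $w\in H^1(\Of)^d$ be divergence free, vanish on $\partial\Omega$, and
solve $-\Delta w+\Rey\QQ(w)+\nabla r=0$ in $\Of$ for some $r$. If
$\norm w_{H^1}\lesssim\eps^{1/2}$ and $\norm w_{L^2(\Gamma)}\lesssim\eps$,
then
\[
 \norm{w-\SO(w|_\Gamma)}_{L^2(\Of)}\lesssim\eps^{7/4}.
\]
\end{lemma}
\begin{proof}
Testing the equations of $w$ and $v$ against each other gives
\[
 \int g\cdot\big(w-\SO(w|_\Gamma)\big)=\Rey\int(w\cdot\nabla v)\cdot w.
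\]
The right side is at most a constant times
\[
 \norm{\nabla v}_{L^6}\norm w^{3/2}\norm w_{L^6}^{1/2}
 \lesssim\eps^{1/4}\norm w^{3/2}\norm g.
\]
Inserting $\norm w\lesssim\eps^{1/2}$ yields $\norm w\lesssim\eps$.
Inserting this improved bound proves the lemma.
\end{proof}

\section{Decay across the interface layer}\label{sec:decay}

In this section the grains have unit size. The \emph{shell} of a grain $G$
is $S_G=\{0<\dist(\cdot,G)<\delta\}$. Different grains have disjoint
shells.

\begin{lemma}[Restriction operator]\label{lem:restrict}
There are linear maps $e_G:H^1(G)^d\to H^1_0(G\cup S_G)^d$ such that
$e_G\varphi=\varphi$ on $G$ and
\[
 \diver e_G\varphi=-\frac1{|S_G|}\int_G\diver\varphi\quad\text{in }S_G,
 \qquad\norm{e_G\varphi}_{H^1}\lesssim\norm\varphi_{H^1(G)}.
\]
Hence $\RR\varphi=\varphi-\sum_Ge_G\varphi$ vanishes on the grains. If
$\diver\varphi=0$ on the grains, then $\diver\RR\varphi=\diver\varphi$.
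\end{lemma}
\begin{proof}
A map along rays from the center of an inscribed ball takes $G$ and $S_G$
to a ball and an adjacent annulus. Its bi-Lipschitz constant depends only
on $\delta$. So $\varphi$ has an extension in $H^1_0(G\cup S_G)^d$ with
uniformly controlled norm, and $S_G$ is a John domain with a uniform
constant. The divergence of the extension has integral
$-\int_G\diver\varphi$ over $S_G$. Remove its oscillation in $S_G$ by
Bogovski\u\i's theorem.
\end{proof}

Fix a unit vector $n$. We call $\omega$ \emph{flat in $B_L$} if two
conditions hold. Every grain meeting $B_L$ lies in $\{z_n\le1\}$, and
every point of $B_L\cap\{z_n\le0\}$ is within distance $R_0+1$ of a grain.
A configuration that fills $\{z_n<0\}$ is flat in every ball. The
configuration $\omega_\eps(y)$ is flat in $B_L$, with $n=n(y)$, when
$\eps L^2$ is small and $L\ge1$.

Below, $Q_r$ is a cube of side $2r$ with its center on $n^\perp$ and one
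axis along $n$. Cubes with different indices are concentric.

\begin{lemma}[Admissible cutoff]\label{lem:cutoff}
There is $r_0$ with the following property. Let $\omega$ be flat in $B_L$,
let $r\ge r_0$ and $Q_{4r}\subset B_L$, and let $Z\in H^1(Q_{4r})^d$ be
admissible. Let $\chi\in C_c^\infty(Q_{2r})$ satisfy
$|\nabla\chi|\lesssim1/r$. Then there is $Y\in H^1_0(Q_{3r})^d$, vanishing
on the grains, such that $\diver Y=Z\cdot\nabla\chi$ and
\[
 \norm{\nabla Y}^2+r^{-2}\norm Z_{L^2(Q_{2r})}^2\lesssim
 \mathcal N:=\int_{Q_{4r}}\Big(\frac{1+|z_n|}r\Big)^{1/2}|\nabla Z|^2.
\]
\end{lemma}
\begin{proof}
The weight varies by a bounded factor on balls of fixed radius. So, for
large $r_0$, \eqref{eq:poincare} gives
\begin{equation}\label{eq:porous}
 \int_{Q_{2r}\cap\{z_n<2\}}(1+|z_n|)^{1/2}|Z|^2\lesssim r^{1/2}\mathcal N.
\end{equation}
On each normal line and for $0<z_n<2r$, Cauchy--Schwarz gives
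\[
 |Z|^2\lesssim\int_0^1|Z|^2\dd s
 +r^{1/2}\int_0^{2r}(1+s)^{1/2}|\partial_nZ|^2\dd s.
\]
Hence $\norm Z^2_{L^2(Q_{2r})}\lesssim r^2\mathcal N$.

The function $h=Z\cdot\nabla\chi$ has mean zero and vanishes on the
grains. Write $h=h_-+h_+$ with $h_-=h1_{\{z_n<2\}}$. The preceding bounds
imply
\[
 \norm{h_+}^2+\norm{(1+|z_n|)h_-}^2\lesssim\mathcal N.
\]
We first move $h_-$ into the free fluid. Let $\eta$ be a radial mollifier
supported in $B_1$. The Newtonian potential $\Psi$ of $\delta_0-\eta$ is
supported in $\overline{B_1}$. The field $Y_1=\nabla\Psi*h_-$ satisfies
$\diver Y_1=h_--\eta*h_-$, and the Fourier transform gives
$\norm{Y_1}_{H^1}\lesssim\norm{h_-}$. Set
\[
 H(z',z_n)=\int_{-\infty}^{z_n}(\eta*h_-)(z',s)\dd s,\qquad
 Y_-=Y_1+\kappa(z_n)H\,n,
\]
where $\kappa$ is smooth, equal to $1$ for $z_n\le3$, and zero for
$z_n\ge4$. Then $\diver Y_-=h_-+\kappa'H$. Apply Hardy's inequality
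\[
 \int_0^\infty\Big|\int_x^\infty g\Big|^2\dd x\le4\int_0^\infty x^2|g|^2\dd x
\]
to $H$ and $\nabla H$, with $x=4-z_n$ and all derivatives placed on $\eta$.
It gives $\norm{Y_-}_{H^1}^2+\norm{\kappa'H}^2\lesssim\mathcal N$.

The divergence of $Y_-$ vanishes on the grains. So $\RR Y_-$ has the same
divergence and obeys the same bound. Its support lies in
$\overline{Q_{2r+3}}$. The remainder $h_+-\kappa'H$ has mean zero and is
supported in the box $Q_{3r}\cap\{z_n>1\}$, which meets no grain.
Bogovski\u\i's theorem in that box gives a field $Y_+$ with this
divergence. Take $Y=\RR Y_-+Y_+$.
\end{proof}

An admissible $Z\in H^1(B_L)^d$ is \emph{force free} if
$\int\nabla Z:\nabla\Phi=0$ for every admissible $\Phi\in H^1$ with compact
support in $B_L$.

\begin{proposition}[No concentration on the interface]\label{prop:decay}
There is $\alpha>0$, depending only on $d$, $\delta$, and $R_0$, with the
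following property. If $\omega$ is flat in $B_L$ and $Z$ is force free in
$B_L$, then
\begin{equation}\label{eq:decay}
 \int_{B_{L/2}\cap\{|z_n|<\ell\}}|\nabla Z|^2
 \lesssim\Big(\frac\ell L\Big)^\alpha\int_{B_L}|\nabla Z|^2,
 \qquad1\le\ell\le L.
\end{equation}
\end{proposition}
\begin{proof}
In Lemma~\ref{lem:cutoff}, take $\chi\ge0$ with $\chi=1$ on $Q_r$. Testing
with $\chi Z-Y$ gives
\begin{equation}\label{eq:cacc}
 \int_{Q_r}|\nabla Z|^2\lesssim\norm{\nabla Z}_{L^2(Q_{4r})}\,\mathcal N^{1/2}.
\end{equation}
Let $E(a,s)$ be the integral of $|\nabla Z|^2$ over the cylinder
$\{|z'|<a,\ |z_n|<s\}$. Put $E^+=E(a+5\sqrt d\,r,4r)$, and assume that the
corresponding cylinder lies in $B_L$. Cover the cylinder of $E(a,r)$ by
cubes $Q_r$ from a grid. The cubes $Q_{4r}$ have bounded overlap and lie
in the cylinder of $E^+$.

Let $0<\tau<1$ and $\tau r\ge1$. The weight in $\mathcal N$ is at most
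$(2\tau)^{1/2}$ for $|z_n|<\tau r$, and it is bounded elsewhere. Summing
\eqref{eq:cacc} and using Cauchy--Schwarz, we find
\[
 E(a,\tau r)^2\le E(a,r)^2
 \le C_0E^+\big(\tau^{1/2}E^++E^+-E(a,\tau r)\big).
\]
Fix $\tau$ with $C_0\tau^{1/2}\le1/2$. The ratio $x=E(a,\tau r)/E^+$ then
satisfies $x^2\le\frac12+C_0(1-x)$. Hence $x\le\mu$ for a constant
$\mu<1$, that is,
\[
 E(a,\tau r)\le\mu\,E(a+5\sqrt d\,r,4r).
\]
Apply this with $r_j=(\tau/4)^jL/(40\sqrt d)$ as long as
$r_j\ge\max(r_0,\ell/\tau)$. The total lateral enlargement is at most
$L/6$. Starting from $a=L/2$, all cylinders therefore stay in $B_L$. The
number of steps is at least $\log(L/\ell)/\log(4/\tau)-C$. This proves
\eqref{eq:decay} with $\alpha=\log(1/\mu)/\log(4/\tau)$.
\end{proof}

\section{The half-space problem and the slip tensor}\label{sec:half}

A \emph{half-space law} with normal $n$ is a probability measure $P$ on
$\CC$ that is invariant under translations in $n^\perp$ and is carried by
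configurations filling $\{z_n<0\}$. No ergodicity is assumed. In this
section, stationary means invariant in law under these translations.
With $\square$ a unit cube of $n^\perp$, write
\[
 \avg X=\E\int_{\square\times\R}X\dd z,\qquad
 \overline U(s)=\E\int_\square U(z'+sn)\dd z'.
\]

Let $e\in n^\perp$. A \emph{stationary solution} with force $e$ is a
stationary random pair $(\omega,U)$ with the following properties. The
law of $\omega$ is $P$, the field $U\in H^1_{\rm loc}(\R^d)^d$ is
admissible, $\avg{|\nabla U|^2}<\infty$, and almost surely
\begin{equation}\label{eq:half}
 \int\nabla U:\nabla\Phi=\int_{n^\perp}e\cdot\Phi
 \quad\text{for all divergence-free }\Phi\in C_c^\infty(\R^d\setminus\omega)^d.
\end{equation}
De Rham's theorem provides a pressure for \eqref{eq:half}. By Ne\v cas's
inequality it is square integrable on each shell. So \eqref{eq:half}
extends to all compactly supported admissible $\Phi\in H^1$.

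\begin{proposition}[The slip tensor]\label{prop:half}
There is a measurable function $U^e(\omega)$, linear in $e$, such that
$(\omega,U^e(\omega))$ is a stationary solution. Every stationary solution
satisfies $U=U^e(\omega)$ almost surely. There is a symmetric linear map
$M=M[P]$ of $n^\perp$ with
\[
 \overline{U^e}(s)=Me\quad(s\ge0),\qquad
 c|e|^2\le Me\cdot e=\avg{|\nabla U^e|^2}\le C|e|^2.
\]
The positive constants $c,C$ depend only on $d$, $\delta$, and $R_0$.
\end{proposition}
\begin{proof}
\emph{Existence.} Let $\mathcal H$ be the space of measurable maps
$\omega\mapsto V(\omega)\in H^1_{\rm loc}(\R^d)^d$ that are admissible,
have $\avg{|\nabla V|^2}<\infty$, and satisfy
$V(\omega-s)=V(\omega)(\cdot+s)$ almost surely for each $s\in n^\perp$.
By \eqref{eq:poincare},
\begin{equation}\label{eq:meanpoincare}
 |\overline V(0)|^2+\avg{1_{\{z_n<1\}}|V|^2}\lesssim\avg{|\nabla V|^2}.
\end{equation}
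Thus $\mathcal H$ is a Hilbert space. Define $U^e\in\mathcal H$ by
\begin{equation}\label{eq:riesz}
 \avg{\nabla U^e:\nabla V}=e\cdot\overline V(0),\qquad V\in\mathcal H.
\end{equation}
Let $\Phi\in C_c^\infty(\R^d)^d$ be divergence free. Let $\beta(\omega)$
be bounded, measurable, and zero whenever $\omega$ meets the support of
$\Phi$. Then
\[
 \Phi^\sharp(\omega)(z)=\int_{n^\perp}\beta(\omega-s)\Phi(z-s)\dd s
\]
belongs to $\mathcal H$. By stationarity, \eqref{eq:riesz} with
$V=\Phi^\sharp$ reads
\[
 \E\Big[\beta\Big(\int\nabla U^e:\nabla\Phi-\int_{n^\perp}e\cdot\Phi\Big)\Big]=0.
\]
We vary $\beta$, and let $\Phi$ run through a countable family that is
$C^1$-dense among the fields supported in each finite union of rational
cubes. This proves \eqref{eq:half}.

\emph{Uniqueness.} For any stationary solution, $Z=U-U^e(\omega)$ is
stationary and force free in every ball. Take expectations in
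\eqref{eq:decay} and divide by $L^{d-1}$. For $L\ge4\ell$ we get
\[
 \avg{1_{\{|z_n|<\ell\}}|\nabla Z|^2}\lesssim(\ell/L)^\alpha\avg{|\nabla Z|^2}.
\]
Letting $L\to\infty$ gives $\nabla Z=0$. Since $Z$ vanishes on the grains,
$Z=0$.

\emph{The tensor.} Incompressibility makes $n\cdot\overline{U^e}$ constant.
It is square integrable on $s<0$ by \eqref{eq:meanpoincare}, so it is
zero. Test \eqref{eq:riesz} with $\phi(z_n)e'$, where
$\phi\in C_c^\infty(0,\infty)$ and $e'\in n^\perp$. This shows that
$\overline{U^e}$ is affine for $s>0$. Finite energy makes it constant, and
we call the constant $Me$. Then
$e'\cdot Me=\avg{\nabla U^{e'}:\nabla U^e}$. Symmetry follows, and
\eqref{eq:meanpoincare} gives the upper bound.

For the lower bound, note that every disc of radius $3$ in $n^\perp$
contains a point at distance at least $\delta$ from $\omega$. Indeed, a
line through a point closer than $\delta$ to a grain crosses the outer
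boundary of its shell within distance $2$. By stationarity, the event
$\{\dist(0,\omega)\ge\delta/2\}$ has probability bounded below. Let
$\beta$ be its indicator. For $|e|=1$, choose a divergence-free $\Phi$
supported in $B_{\delta/4}$ with $\int_{n^\perp}\Phi=e$ and
$\norm\Phi_{C^1}\lesssim1$. Then
$e\cdot\overline{\Phi^\sharp}(0)\gtrsim1$ and
$\avg{|\nabla\Phi^\sharp|^2}\lesssim1$. Equation \eqref{eq:riesz} now gives
$\avg{|\nabla U^e|^2}\gtrsim1$.
\end{proof}

\section{The slip law}\label{sec:slip}

Extend $w_\eps$ and $F_\eps$ by zero. For $y\in\Gamma$, set
\[
 W_\eps(y,z)=\eps^{-1}w_\eps(y+\eps z),\qquad
 H_\eps(y,z)=\eps F_\eps(y+\eps z).
\]
A ball of radius $r$ meets $\Gamma$ in area $O(r^{d-1})$. Fubini's theorem
and \eqref{eq:bounds} therefore give, for all $R\ge1$,
\begin{equation}\label{eq:blowbounds}
 \int_\Gamma\!\int_{B_R}|\nabla W_\eps|^2\lesssim R^{d-1},\qquad
 \int_\Gamma\!\int_{B_R}|H_\eps|^{3/2}\lesssim\eps^{1/2}R^{d-1}.
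\end{equation}
Let $\Phi$ be admissible for $\omega_\eps(y)$ and compactly supported in
$\eps^{-1}(\Omega-y)$. Then \eqref{eq:w} becomes
\begin{equation}\label{eq:bloweq}
 \int\nabla W_\eps:\nabla\Phi
 =\int_{\eps^{-1}(\Gamma-y)}\sigma(y+\eps z)\cdot\Phi\dd S+\int H_\eps\cdot\Phi.
\end{equation}

\begin{proposition}[Limit of the layer]\label{prop:blowup}
Assume \eqref{eq:stat}. For almost every $y$, the measure $P_y$ is a
half-space law with normal $n(y)$, and $M(y)=M[P_y]$ is measurable in $y$.
Let $y$ be uniformly distributed on $\Gamma$. Then
$(y,\omega_\eps(y),W_\eps(y,\cdot))$ converges in law, in
$\Gamma\times\CC\times L^2_{\rm loc}$, to $(y,\omega,U_y(\omega))$. Given
$y$, the configuration $\omega$ has law $P_y$, and $U_y$ is the stationary
solution with force $t(y)$.
\end{proposition}
\begin{proof}
By \eqref{eq:blowbounds} and \eqref{eq:poincare}, $W_\eps$ is bounded in
$L^2(\Gamma;H^1(B_R))$ for each $R$. The laws are thus tight. Let $\Pi$ be
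a subsequential limit, and let $\Pi_y$ be its conditional law given $y$.

Let $X$ be a smooth tangent field on $\Gamma$. Its flow at time $\eps$
sends $y$ to $y+\eps X(y)+O(\eps^2)$ and has Jacobian $1+O(\eps)$. Moving
the base point in this way translates $(\omega_\eps(y),W_\eps(y,\cdot))$
by $X(y)+O(\eps)$. It changes the law of the triple by $O(\eps)$ in total
variation. Translations are continuous, so $\Pi$ is invariant under
translation by $X(y)$. Use countably many fields $X$ whose values are
dense in every tangent space. It follows that $\Pi_y$ is invariant under
translations in $n(y)^\perp$ for almost every $y$.

By Skorokhod's theorem we may assume that the triples converge almost
surely to a limit $(y,\omega,W)$. By \eqref{eq:blowbounds}, we may also
assume that $H_\eps\to0$ in $L^{3/2}_{\rm loc}$ almost surely. The limit
$\omega$ fills $\{z\cdot n(y)<0\}$, and $W$ is admissible. Fatou's lemma
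and \eqref{eq:blowbounds} give
$\E\int_{B_R}|\nabla W|^2\lesssim R^{d-1}$ for all $R\geq1$. By stationarity
and monotone convergence, $\avg{|\nabla W|^2}<\infty$ under $\Pi_y$ for
almost every $y$.

A divergence-free $\Phi\in C_c^\infty(\R^d\setminus\omega)^d$ is
eventually admissible for the approximating configurations. We pass to the
limit in \eqref{eq:bloweq}. Since $\int_{n^\perp}n\cdot\Phi=0$, the
pressure $p_0$ drops out and we obtain \eqref{eq:half} with $e=t(y)$.
Proposition~\ref{prop:half} gives $W=U_y(\omega)$ almost surely. This
determines $\Pi$, so the whole sequence converges.

In particular, $M(y)t(y)$ is measurable. The same argument applies to the
Stokes flow in $\Omega_\eps$ driven by any smooth tangential force on
$\Gamma$. Hence $M$ is measurable.
\end{proof}

\begin{lemma}[Layer integrals]\label{lem:layer}
Assume \eqref{eq:stat}. Let $\Psi_0(x,s)$ and $\Psi_1(x,s)$ be smooth and
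vanish for $|s|\ge3$. Then
\[
 \frac1\eps\int\Big(\Psi_0\big(x,\tfrac\rho\eps\big)\cdot\frac{w_\eps}\eps
 +\Psi_1\big(x,\tfrac\rho\eps\big):\nabla w_\eps\Big)\dd x
 \longrightarrow\int_\Gamma
 \avg{\Psi_0(y,z_n)\cdot U_y+\Psi_1(y,z_n):\nabla U_y}\dd S.
\]
\end{lemma}
\begin{proof}
Choose a radial $k\in C_c^\infty(\R^d)$ with $k\ge0$ and $k>0$ on
$\overline{B_4}$. Put $\bar k(s)=\int_{n^\perp}k(z'+sn)\dd z'$, which does
not depend on $n$. For $|\rho(x)|\le3\eps$,
\[
 \eps^{1-d}\int_\Gamma k\big((x-y)/\eps\big)\dd S(y)
 =\bar k(\rho(x)/\eps)+O(\eps).
\]
Also $\rho(y+\eps z)/\eps=z\cdot n(y)+O(\eps)$ for bounded $z$. By Fubini's
theorem, the left side in the lemma equals
\[
 \int_\Gamma\int\frac{k(z)}{\bar k(z_n)}
 \big(\Psi_0(y,z_n)\cdot W_\eps+\Psi_1(y,z_n):\nabla W_\eps\big)\dd z\dd S(y)+O(\eps).
\]
After an integration by parts, the inner integral is a continuous function
of $(y,W_\eps)\in\Gamma\times L^2_{\rm loc}$. It is bounded in
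$L^2(\Gamma)$, hence uniformly integrable. Apply
Proposition~\ref{prop:blowup}. In the limit, stationarity allows the
integration in $z'$, which cancels the factor $k/\bar k$.
\end{proof}

To formulate the effective problem, let $\mathcal V$ be the space of
divergence-free $\varphi\in H^1(\Of)^d$ with $\varphi=0$ on
$\partial\Omega$ and $\varphi\cdot n=0$ on $\Gamma$. Put
\[
 a_\eps(u,\varphi)=2\int_{\Of}\mathbb D(u):\mathbb D(\varphi)
 +\frac1\eps\int_\Gamma M^{-1}u\cdot\varphi.
\]
The weak form of the Navier--Stokes equations with \eqref{eq:saffman} asks
for $u_\eps^{\mathrm S}\in u_0+\mathcal V$ such that
\begin{equation}\label{eq:effective}
 a_\eps(u_\eps^{\mathrm S},\varphi)
 +\Rey\int_{\Of}(u_\eps^{\mathrm S}\cdot\nabla u_\eps^{\mathrm S})\cdot\varphi
 =\int_{\Of}f\cdot\varphi,\qquad\varphi\in\mathcal V.
\end{equation}

\begin{theorem}[The Beavers--Joseph--Saffman law]\label{thm:slip}
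Assume \eqref{eq:laminar}, and let the media have local statistics
$(P_y)$. Set $M(y)=M[P_y]$ and $u_1=\SO(Mt)$, extended by zero to $D$.
Then
\begin{equation}\label{eq:weaklimit}
 \eps^{-1}u_\eps|_\Gamma\rightharpoonup Mt\quad\text{in }L^2(\Gamma)^d.
\end{equation}
For small $\eps$, problem \eqref{eq:effective} has a unique solution, and
\begin{equation}\label{eq:main}
 \norm{u_\eps-u_0-\eps u_1}_{L^2(\Omega)}
 +\norm{u_\eps-u_\eps^{\mathrm S}}_{L^2(\Of)}=o(\eps).
\end{equation}
Every sequence of media has a subsequence to which these conclusions
apply.
\end{theorem}
\begin{proof}
Let $\psi$ be a smooth vector field. For $0<\tau<1$, let
$\phi_\tau\in C_c^\infty(0,\tau)$ be nonnegative with integral $1$.
Integration along normal lines and \eqref{eq:bounds} give
\[
 \Big|\frac1\eps\int_\Gamma\psi\cdot w_\eps
 -\frac1{\eps^2}\int\phi_\tau(\rho/\eps)\,\psi\cdot w_\eps\dd x\Big|
 \le C_\psi(\tau^{1/2}+\eps).
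\]
The second term tends to $\int_\Gamma\psi\cdot Mt$, by
Lemma~\ref{lem:layer} and Proposition~\ref{prop:half}. Let $\tau\to0$.
Since $\eps^{-1}w_\eps$ is bounded in $L^2(\Gamma)$ and $u_\eps=w_\eps$ on
$\Gamma$, this proves \eqref{eq:weaklimit}. Lemma~\ref{lem:observe} and
\eqref{eq:bounds} yield
\begin{equation}\label{eq:transfer}
 \norm{u_\eps-u_0-\eps u_1}_{L^2(\Omega)}
 \lesssim\eps\norm{\eps^{-1}w_\eps-Mt}_{H^{-1/2}(\Gamma)}+\eps^{3/2}.
\end{equation}
The right side is $o(\eps)$ because $L^2(\Gamma)$ embeds compactly in
$H^{-1/2}(\Gamma)$.

For the effective problem, $w^{\mathrm S}=u_\eps^{\mathrm S}-u_0$ must
satisfy
\begin{equation}\label{eq:ws}
 a_\eps(w^{\mathrm S},\varphi)+\Rey\int_{\Of}\QQ(w^{\mathrm S})\cdot\varphi
 =\int_\Gamma t\cdot\varphi,\qquad\varphi\in\mathcal V.
\end{equation}
We claim that for small $\eps$,
\[
 \Rey\Big|\int_{\Of}(\varphi\cdot\nabla u_0)\cdot\varphi\Big|
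 \le\frac{1+\vartheta}2\,a_\eps(\varphi,\varphi),\qquad\varphi\in\mathcal V.
\]
Otherwise, take a sequence of counterexamples with
$a_\eps(\varphi,\varphi)=1$. By Korn's inequality, a subsequence converges
weakly in $H^1$ and strongly in $L^2$. Its limit is divergence free, lies
in $H^1_0(\Of)^d$, and has $\norm{\nabla\varphi}\le1$. This contradicts
\eqref{eq:laminar}.

The proof of Proposition~\ref{prop:reduction} now gives existence and
uniqueness, with $\norm{w^{\mathrm S}}_{H^1}\lesssim\eps^{1/2}$ and
$\norm{w^{\mathrm S}}_{L^2(\Gamma)}\lesssim\eps$. Every tangential field
$\varphi\in H^{1/2}(\Gamma)^d$ has an extension in $\mathcal V$ of
comparable norm. So \eqref{eq:ws} implies
\begin{equation}\label{eq:wsrate}
 \Big|\int_\Gamma M^{-1}(\eps^{-1}w^{\mathrm S}-Mt)\cdot\varphi\Big|
 \lesssim\eps^{1/2}\norm\varphi_{H^{1/2}(\Gamma)}.
\end{equation}
Hence $\eps^{-1}w^{\mathrm S}\rightharpoonup Mt$ in $L^2(\Gamma)^d$. By
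Lemma~\ref{lem:observe}, $u_\eps^{\mathrm S}=u_0+\eps u_1+o(\eps)$ in
$L^2(\Of)$. This completes \eqref{eq:main}.
\end{proof}

\begin{remark}
For Stokes flow with $f=0$, we have $\int\nabla u_\eps:\nabla w_\eps=0$.
Equations \eqref{eq:w} and \eqref{eq:weaklimit} then give the reduction
of the dissipated power:
\[
 \int|\nabla u_\eps|^2=\int|\nabla u_0|^2-\eps\int_\Gamma Mt\cdot t\dd S+o(\eps).
\]
\end{remark}

\section{Periodic and random media}\label{sec:media}

Let $\lambda$ be a random configuration that fills $\R^d$ and whose law is
invariant under all translations. Let $\omega_\eps$ consist of the grains
of $\lambda$ contained in $\eps^{-1}\overline D$. After $R_0$ is enlarged,
$\omega_\eps$ fills $\eps^{-1}D$ for small $\eps$.

Let $\lambda^n$ consist of the grains contained in $\{z_n\le0\}$. Its law
is a half-space law. We denote its slip tensor by $M(n)$ and set
$M(n)n=0$. If the law of $\lambda$ is invariant under orthogonal maps,
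uniqueness in Proposition~\ref{prop:half} shows that $M(n)$ is a constant
multiple of the tangential projection. This is Saffman's scalar law.

If $\Lambda$ is a configuration that fills $\R^d$ and is periodic under a
lattice $\mathcal L$, we define $M(n)$ from $\lambda=\Lambda-\theta$. Here
$\theta$ is uniform on $\T=\R^d/\mathcal L$.

\subsection{Identification of the local statistics}

\begin{theorem}[Bodies cut from a homogeneous medium]\label{thm:ergodic}
The conclusions of Theorem~\ref{thm:slip} hold as $\eps\to0$, with
$M(y)=M(n(y))$, in each of the following cases.
\begin{enumerate}
\item[(a)] The body is cut from a periodic configuration $\Lambda$, and
$\{y\in\Gamma:n(y)\parallel k\}$ has zero area for every nonzero $k$ in the
dual lattice.
\item[(b)] The body is cut from an ergodic $\lambda$. Whenever
$\{y\in\Gamma:n(y)=m\}$ has positive area, $\lambda$ is also ergodic under
translations in $m^\perp$. The convergence then holds in probability.
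\end{enumerate}
\end{theorem}

The conditions on the normals hold if $\Gamma$ is strictly convex or real
analytic. In (b) they hold for every $\Gamma$ when $\lambda$ is mixing.

\begin{proof}
Suppose that $k\ne0$ and that $\{n\parallel k\}$ has zero area. By the
coarea formula, the image of $\dd S$ under $y\mapsto k\cdot y$ is
absolutely continuous. The Riemann--Lebesgue lemma gives
\begin{equation}\label{eq:RL}
 \int_\Gamma\psi(y)e^{2\pi\mathrm ik\cdot y/\eps}\dd S\longrightarrow0,
 \qquad\psi\in L^1(\Gamma).
\end{equation}

In case (a), put $\theta_\eps(y)=y/\eps$ modulo $\mathcal L$. By
\eqref{eq:RL}, $(y,\theta_\eps(y))$ equidistributes in $\Gamma\times\T$.
Suppose that $y_\eps\to y$ and $\theta_\eps(y_\eps)\to\theta$. Then
$\omega_\eps(y_\eps)\to(\Lambda-\theta)^{n(y)}$, unless a grain $G$ of
$\Lambda-\theta$ has $\max_Gz_n=0$. For each $y$ this exception is a null
set of $\theta$. The extended continuous mapping theorem gives
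\begin{equation}\label{eq:phase}
 \big(y,\theta_\eps(y),\omega_\eps(y)\big)\longrightarrow
 \big(y,\theta,(\Lambda-\theta)^{n(y)}\big)\quad\text{in law}.
\end{equation}
This contains \eqref{eq:stat}.

For (b), note that $O(L^{d-1})$ grains meet
$B_{L+1}\cap\{|z_n|\le2\}$. Averaging over translations along $n$ gives,
for $0<\tau\le1\le L$,
\begin{equation}\label{eq:touch}
 \mathbb P\big(\text{some grain $G$ of $\lambda$ meets $B_L$ and has }
 |\max\nolimits_Gz_n|\le\tau\big)\lesssim L^{d-1}\tau.
\end{equation}
In $B_{L+1}$, the surface $\eps^{-1}(\Gamma-y)$ is within $O(\eps L^2)$ of
$n(y)^\perp$. Hence
\begin{equation}\label{eq:same}
 \mathbb P\big(\omega_\eps(y)\text{ and }(\lambda-y/\eps)^{n(y)}
 \text{ differ in a grain meeting }B_L\big)\lesssim\eps L^{d+1}.
\end{equation}
In \eqref{eq:stat} we may therefore replace $\omega_\eps(y)$ by
$(\lambda-y/\eps)^{n(y)}$. By \eqref{eq:touch}, the map
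$y\mapsto F(y,\lambda^{n(y)})$ is continuous into $L^2(\mathbb P)$. We
approximate it by step functions. It remains to consider a Borel set
$A\subset\Gamma$ and a mean-zero $H\in L^2(\mathbb P)$. If $\mu_H$ is the
spectral measure of $H$, then
\[
 \E\Big|\int_AH(\lambda-y/\eps)\dd S\Big|^2
 =\int\Big|\int_Ae^{2\pi\mathrm ik\cdot y/\eps}\dd S\Big|^2\dd\mu_H(k).
\]
By \eqref{eq:RL}, the integrand tends to zero except at the origin and on
countably many lines $\R m$, those for which $\{n=m\}$ has positive area.
The ergodicity assumptions say that $\mu_H$ gives no mass to these sets.
Thus \eqref{eq:stat} holds in probability for each $F$. Since
$C(\Gamma\times\CC)$ is separable, every sequence has a subsequence along
which it holds almost surely for all $F$. Apply Theorem~\ref{thm:slip}
along it.
\end{proof}

\subsection{A local formula and an algebraic rate}

Let $L$ be large and let $\omega$ be flat in $B_L$. Let $\mathcal V_L$ be
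the space of admissible fields in $H^1_0(B_L)^d$, with norm
$\norm{\nabla\Phi}$. By \eqref{eq:poincare},
\begin{equation}\label{eq:slab}
 \norm\Phi_{L^2(n^\perp)}+\norm\Phi_{H^1(|z_n|<1)}\lesssim\norm{\nabla\Phi},
 \qquad\Phi\in\mathcal V_L.
\end{equation}
For $e\in\R^d$, let $U_L\in\mathcal V_L$ represent the functional
$\Phi\mapsto\int_{n^\perp}e\cdot\Phi$. Fix a smooth radial function $k$
supported in $B_{1/4}$ with $\int_{n^\perp}k=1$. Put
\[
 k_L(z)=L^{1-d}k(z/L),\qquad M_L(n,\omega)e=\int_{n^\perp}k_LU_L.
\]
By \eqref{eq:slab}, $|M_L|\lesssim1$. The matrix $M_L$ depends only on the
grains meeting $B_L$, and $M_Ln=0$. It is a Borel function of
$(n,\omega)$. Indeed, it is the limit of the continuous functions obtained
by replacing the constraint on the grains with a penalty.

We shall compare nearby surfaces. Let $\Sigma$ be a graph over $n^\perp$
whose height and slope in $B_L$ are at most $\tau\le1$. Integration along
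normal lines gives, for $\Phi\in H^1_0(B_L)$,
\begin{equation}\label{eq:graph}
 \Big|\int_\Sigma\Phi-\int_{n^\perp}\Phi\Big|
 \lesssim\tau^{1/2}L^{(d-1)/2}\norm\Phi_{H^1(|z_n|<1)}.
\end{equation}

\begin{lemma}[Locality]\label{lem:local}
Let $W\in H^1(B_L)^d$ be admissible. Suppose that
\[
 \Big|\int\nabla W:\nabla\Phi-\int_{n^\perp}e\cdot\Phi\Big|
 \le\eta L^{(d-1)/2}\norm{\nabla\Phi},\qquad\Phi\in\mathcal V_L.
\]
Then
\[
 \Big|\int_{n^\perp}k_LW-M_L(n,\omega)e\Big|
 \lesssim\eta+L^{-\alpha/2}L^{(1-d)/2}\norm{\nabla W}_{L^2(B_L)}.
\]
\end{lemma}
\begin{proof}
Let $W_0$ be the projection of $W$ onto $\mathcal V_L$ for the Dirichlet
form. Then $\norm{\nabla(W_0-U_L)}\le\eta L^{(d-1)/2}$, and
\eqref{eq:slab} gives the first error. The field $Z=W-W_0$ is force free,
and $\norm{\nabla Z}\le\norm{\nabla W}$. By \eqref{eq:poincare} and the
trace inequality, $\int_{n^\perp\cap B_{L/4}}|Z|^2$ is controlled by the
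left side of \eqref{eq:decay} with a fixed $\ell$. This gives the second
error.
\end{proof}

\begin{proposition}[Continuity in the normal]\label{prop:holder}
For every stationary $\lambda$, periodic media included,
\begin{equation}\label{eq:ML}
 |M(n)-\E M_L(n,\lambda^n)|\lesssim L^{-\alpha/2}.
\end{equation}
The function $M(n)$ is H\"older continuous on the unit sphere.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:local} to $U^e$ with $\eta=0$ and take expectations.
This gives \eqref{eq:ML}. Now let $L|n-n'|$ be small. By \eqref{eq:touch},
the same grains of $\lambda^n$ and $\lambda^{n'}$ meet $B_L$, except with
probability $O(L^d|n-n'|)$. When they agree, \eqref{eq:graph} and
\eqref{eq:slab} compare both the forces and the averages in the
definition of $M_L$. Thus
\[
 |M(n)-M(n')|\lesssim L^{-\alpha/2}+L^d|n-n'|+(L|n-n'|)^{1/2}.
\]
Take $L=|n-n'|^{-1/(2d)}$.
\end{proof}

We call $\lambda$ \emph{polynomially mixing} if there are $C,a_1>0$ and
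$a_2\in(0,1)$ such that
\begin{equation}\label{eq:mix}
 |\operatorname{Cov}(F,F')|\le CL^{a_1}|z_1-z_2|^{-a_2}
\end{equation}
whenever $L\ge1$, $|F|,|F'|\le1$, and $F,F'$ depend only on the grains
meeting $z_1+B_L$ and $z_2+B_L$, respectively. An example is the saturated
random sequential packing of unit-diameter balls, each shrunk about its
center to create a gap. That packing is determined locally by a Poisson
process, within a radius that has exponential tails \cite{SPY}.

\begin{theorem}[Algebraic rate]\label{thm:rate}
Assume \eqref{eq:laminar}, and let the body be cut from a polynomially
mixing $\lambda$. There is $\gamma>0$, depending only on
$d,\delta,R_0,a_1,a_2$, such that, with $M(y)=M(n(y))$,
\[
 \E\norm{u_\eps-u_0-\eps u_1}_{L^2(\Omega)}
 +\E\norm{u_\eps-u_\eps^{\mathrm S}}_{L^2(\Of)}\le C\eps^{1+\gamma}.
\]
\end{theorem}
\begin{proof}
Let $L$ be large with $\eps L^2$ small, and let
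$\norm\psi_{C^1(\Gamma)}\le1$. The surface $\eps^{-1}(\Gamma-y)$ is a graph
as in \eqref{eq:graph} with $\tau\lesssim\eps L^2$. For
$\Phi\in\mathcal V_L$ we have
$\norm\Phi_{L^3}\lesssim L\norm{\nabla\Phi}$. By \eqref{eq:bloweq},
Lemma~\ref{lem:local} applies to $W_\eps(y,\cdot)$ with $e=t(y)$ and
\[
 \eta(y)\lesssim(\eps L^2)^{1/2}+L\norm{H_\eps(y,\cdot)}_{L^{3/2}(B_L)}.
\]
Using \eqref{eq:blowbounds}, we obtain
\begin{equation}\label{eq:rate1}
 \int_\Gamma\Big|\int_{n(y)^\perp}k_LW_\eps(y,\cdot)
 -M_L(n(y),\omega_\eps(y))t(y)\Big|\dd S\lesssim\eps^{1/3}L^3+L^{-\alpha/2}.
\end{equation}
In the first term, replace $n(y)^\perp$ by $\eps^{-1}(\Gamma-y)$, applying
\eqref{eq:graph} to $k_LW_\eps$. For $x\in\Gamma$,
\[
 \eps^{1-d}\int_\Gamma\psi(y)k_L\big((x-y)/\eps\big)\dd S(y)=\psi(x)+O(\eps L).
\]
Fubini's theorem therefore gives
\begin{equation}\label{eq:rate2}
 \int_\Gamma\psi(y)\cdot\int_{n(y)^\perp}k_LW_\eps(y,\cdot)\dd S
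 =\frac1\eps\int_\Gamma\psi\cdot w_\eps\dd S+O\big((\eps L^2)^{1/2}\big).
\end{equation}

By \eqref{eq:same}, replacing $\omega_\eps(y)$ with
$(\lambda-y/\eps)^{n(y)}$ in $M_L$ costs $O(\eps L^{d+1})$ in the mean.
The resulting integral of $\psi\cdot M_Lt$ has expectation
$\int_\Gamma\psi\cdot Mt+O(L^{-\alpha/2})$, by \eqref{eq:ML}. Its variance
is $O(L^{a_1}\eps^{a_2})$, by \eqref{eq:mix} and the integrability of
$|y-y'|^{-a_2}$ on $\Gamma\times\Gamma$. Combine these facts with
\eqref{eq:rate1} and \eqref{eq:rate2}, and let $L$ be a small power of
$1/\eps$. For $X=\eps^{-1}w_\eps-Mt$ and some $\gamma_1>0$, we get
\begin{equation}\label{eq:rate3}
 \E\Big|\int_\Gamma\psi\cdot X\Big|\lesssim\eps^{\gamma_1}\norm\psi_{C^1},
 \qquad\norm X_{L^2(\Gamma)}\lesssim1.
\end{equation}

Expand the components of $X$ in eigenfunctions of the Laplace--Beltrami
operator. Their $C^1$ norms grow polynomially. Use the first bound in
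\eqref{eq:rate3} for the first $J$ coefficients and the second bound for
the tail. This gives
\[
 \E\norm X_{H^{-1/2}}\lesssim J^C\eps^{\gamma_1}+J^{-1/(2(d-1))}.
\]
Let $J$ be a small power of $1/\eps$ and apply \eqref{eq:transfer}.

Finally, consider $X^{\mathrm S}=\eps^{-1}w^{\mathrm S}-Mt$, which is
tangential and bounded in $L^2(\Gamma)$. The field $M\psi$ is H\"older
continuous by Proposition~\ref{prop:holder}. Use a tangential
mollification of it as $\varphi$ in \eqref{eq:wsrate}, at a scale that is
a small power of $\eps$. This gives \eqref{eq:rate3} for $X^{\mathrm S}$,
with a possibly smaller exponent. The same expansion and
Lemma~\ref{lem:observe} finish the proof.
\end{proof}

\section{Darcy's law and the pressure jump}\label{sec:darcy}

We now work in case (a) of Theorem~\ref{thm:ergodic}. For $\xi\in\R^d$,
let $(N^\xi,\pi^\xi)$ be the periodic solution of
\[
 -\Delta N^\xi+\nabla\pi^\xi=\xi,\quad\diver N^\xi=0\quad\text{outside }\Lambda,
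 \qquad N^\xi=0\quad\text{on }\Lambda.
\]
We normalize $\pi^\xi$ to have mean zero and extend it by zero to the
grains. The mean of $N^\xi$ is $K\xi$, where the permeability $K$ is
symmetric and positive definite. The skew matrix
$A^\xi_{ij}=\Delta^{-1}(\partial_jN_i^\xi-\partial_iN_j^\xi)$ belongs to
$H^2(\T)$ and satisfies $\diver A^\xi=N^\xi-K\xi$.

Fix smooth cutoffs $\chi_\pm$. The function $\chi_+(s)$ equals $1$ for
$s\le1/2$ and $0$ for $s\ge1$. The function $\chi_-(s)$ equals $1$ for
$s\le-3$ and $0$ for $s\ge-2$. Given $n$ and $\theta$, evaluate $N^n$,
$\pi^n$, and $A^n$ at $z+\theta$, and evaluate $\chi_\pm$ at $z_n$. The
field
\[
 V^n=Kn+\diver(\chi_+A^n)
\]
joins the periodic flow $N^n$ to the uniform flow $Kn$. Let $U^e$ be the
stationary solution for $(\Lambda-\theta)^n$. Define $m(n)\in n^\perp$ by
\begin{align}
 \mathcal J(n,e)&=\big\langle\nabla U^e:\nabla V^n-\nabla(\chi_-U^e):\nabla N^n
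 +(\pi^n-z_n)\diver(\chi_-U^e)\big\rangle,\label{eq:J}\\
 m(n)\cdot e&=\frac{\mathcal J(n,e)-e\cdot Kn}{n\cdot Kn}.\label{eq:m}
\end{align}
The integrand in \eqref{eq:J} vanishes outside $-3\le z_n\le1$. So $m$ is
bounded.

Extend $p_\eps$ to each grain by its mean over the corresponding shell,
and call the result $\widetilde p_\eps$.

\begin{theorem}[Darcy's law with a pressure jump]\label{thm:darcy}
Assume \eqref{eq:laminar} and case (a) of Theorem~\ref{thm:ergodic}. In the
sense of distributions in $D$,
\[
 \widetilde p_\eps\longrightarrow p^{\mathrm D},\qquad
 \eps^{-2}u_\eps\longrightarrow u^{\mathrm D}=K(f-\nabla p^{\mathrm D}).
\]
Here $p^{\mathrm D}\in L^2(D)$ is the very weak solution of
\begin{equation}\label{eq:darcy}
 \diver K(f-\nabla p^{\mathrm D})=0\quad\text{in }D,\qquad
 p^{\mathrm D}=p_0+m(n)\cdot t\quad\text{on }\Gamma.
\end{equation}
\end{theorem}
\begin{proof}
Let $g\in C_c^\infty(D)^d$ and $h\in C_c^\infty(D)$. Solve
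$\diver K(g-\nabla q)=h$ in $D$ with $q=0$ on $\Gamma$. Put
$\xi=g-\nabla q$ and extend it smoothly. On $\Gamma$ we have $\xi=an$ with
$a=-\partial_nq$. The solution of \eqref{eq:darcy} satisfies
\begin{equation}\label{eq:darcyweak}
 \int_Dg\cdot u^{\mathrm D}-\int_Dhp^{\mathrm D}
 =\int_Df\cdot K\xi-\int_\Gamma a\,(p_0+m\cdot t)\,n\cdot Kn.
\end{equation}
For smooth boundary data this is Green's formula, and it extends to $L^2$
data by continuity. We show that
$\eps^{-2}\int g\cdot u_\eps-\int h\widetilde p_\eps$ tends to the right
side of \eqref{eq:darcyweak}.

\emph{Step 1: the test field.} Extend $K\xi$ from $D$ to a field
$\zeta\in H^1_0(\Omega)^d$ with constant divergence in $\Of$. This is
possible because $\Of$ is connected. From now on, periodic functions are
evaluated at $x/\eps$ and cutoffs at $\rho/\eps$. Set
\[
 V_0=\zeta+\eps\diver_x\big(\chi_+A^{\xi(x)}\big).
\]
Skew symmetry gives $\diver V_0=\diver\zeta$. On $\overline D$,
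\[
 V_0=N^{\xi(x)}+\eps\sum_jA^{e_j}\nabla\xi_j.
\]
The first term vanishes on the grains. Let $V=\RR V_0$, with $\RR$ scaled
by $\eps$. Lemma~\ref{lem:restrict} gives
\[
 \norm{\nabla(V-V_0)}\lesssim1,\qquad\norm{V-V_0}\lesssim\eps,\qquad
 \norm{V-V_0}_{L^2(\Gamma)}\lesssim\eps^{1/2}.
\]
In particular, $V$ is bounded in $L^3$, and $V\rightharpoonup K\xi$ in
$L^2(D)^d$. Also $V\rightharpoonup K\xi$ in $L^2(\Gamma)^d$. This follows
from \eqref{eq:RL} and the trace bound
$\norm{\Psi(\cdot/\eps)}_{L^2(\Gamma)}\lesssim\norm\Psi_{H^1(\T)}$.

Both pressures have mean zero on $\Of$. The divergence formula in
Lemma~\ref{lem:restrict} thus gives
$\int(p_\eps-p_0)\diver V=\int h\widetilde p_\eps$. Testing \eqref{eq:w}
with $V$ and using \eqref{eq:bounds}, we obtain
\begin{equation}\label{eq:step1}
 \int\nabla w_\eps:\nabla V_0-\int h\widetilde p_\eps
 \longrightarrow\int_Df\cdot K\xi+\int_\Gamma a\,(t-p_0n)\cdot Kn.
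\end{equation}

\emph{Step 2: cancellation in the bulk.} Every grain of $\eps\Lambda$ that
meets $\{\rho\le-2\eps\}$ lies in $D$. So $\chi_-\xi_jw_\eps$ is a valid
test field for the scaled equation of $N^{e_j}$. The terms containing
$\nabla\xi$ are $O(\eps^{-1}\norm{w_\eps}_{L^2(D)})=O(\eps^{1/2})$. Summing
over $j$ gives
\[
 \frac1{\eps^2}\int\chi_-\xi\cdot w_\eps
 =\frac1\eps\int\big(\nabla_zN^\xi:\nabla(\chi_-w_\eps)
 -\pi^\xi\diver(\chi_-w_\eps)\big)+O(\eps^{1/2}).
\]
Here $\nabla_z$ differentiates only in the fast variables. For small
$\eps$, the left side equals
$\eps^{-2}\int g\cdot u_\eps+\eps^{-2}\int q\diver(\chi_-w_\eps)$.

Next, $\nabla V_0=\eps^{-1}\Xi+O_{L^2}(1)$, where $\Xi$ collects the
derivatives of $\chi_+(N^\xi-K\xi)+\chi_+'A^\xi\nabla\rho$ in the fast
variables $x/\eps$ and $\rho/\eps$. Consequently,
\begin{multline*}
 \int\nabla w_\eps:\nabla V_0-\frac1{\eps^2}\int g\cdot u_\eps\\
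 =\frac1\eps\int\Big(\nabla w_\eps:\Xi-\nabla(\chi_-w_\eps):\nabla_zN^\xi
 +\big(\pi^\xi+\tfrac q\eps\big)\diver(\chi_-w_\eps)\Big)+O(\eps^{1/2}).
\end{multline*}
The integrand vanishes outside $-3\eps\le\rho\le\eps$. In that strip,
$\xi=an+O(\eps)$ and $q/\eps=-a\rho/\eps+O(\eps)$, with $a$ and $n$ extended
along normals. By \eqref{eq:bounds}, these two remainders contribute
$O(\eps)$.

\emph{Step 3: the layer.} What remains is an integral as in
Lemma~\ref{lem:layer}, except that its coefficients also contain periodic
factors in $L^2(\T)$. Append the phase $\theta_\eps(y)$ to the triple in
Proposition~\ref{prop:blowup}. By that proposition and \eqref{eq:phase},
the joint limit has $\omega=(\Lambda-\theta)^{n(y)}$ and
$W=U_y(\omega)$. The proof of Lemma~\ref{lem:layer} then applies to smooth
periodic factors, which are evaluated at $z+\theta$ in the limit. The
strip is covered by $O(\eps^{1-d})$ periodic cells. So, by
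\eqref{eq:bounds}, both sides are controlled by the $L^2(\T)$ norms of the
factors, and the general case follows by density. Hence
\begin{equation}\label{eq:step3}
 \int\nabla w_\eps:\nabla V_0-\frac1{\eps^2}\int g\cdot u_\eps
 \longrightarrow\int_\Gamma a\,\mathcal J(n,t)\dd S.
\end{equation}
Subtracting \eqref{eq:step3} from \eqref{eq:step1} and using \eqref{eq:m}
gives the right side of \eqref{eq:darcyweak}.
\end{proof}

\section{Concluding remarks}

The law of Beavers, Joseph, and Saffman holds to first order on every
smooth interface, for every arrangement of separated convex grains
without large holes, once a subsequence has been chosen to fix the local
statistics. Curvature does not enter the slip tensor. For a body cut from
a homogeneous medium without resonant flat faces, no subsequence is
needed, and only the direction of the normal matters.
Table~\ref{tab:scope} lists the results and their hypotheses.

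The proof separates two tasks. Dissipation and the smoothing of the free
flow reduce the problem to one weak limit on $\Gamma$.
Proposition~\ref{prop:decay} shows that this limit is determined by
nearby grains. Neither step requires an expansion of the layer or a rate
of convergence of the layer to a constant state.

Some questions are not settled here. The exponent $\gamma$ comes from
hole filling and is not claimed to be sharp; for flat periodic beds the
value $1/2$ is known \cite{JM00}. We prove no rate for curved periodic
interfaces. The Darcy law and the pressure jump are established only for
periodic media, because their proof uses the periodic potential $A^\xi$.
Touching grains, unbounded holes, and interfaces that meet the container
wall are excluded.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.22\textwidth}
>{\raggedright\arraybackslash}p{.38\textwidth}
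>{\raggedright\arraybackslash}p{.32\textwidth}@{}}
\toprule
Medium & Conclusion & Interface\\
\midrule
Arbitrary, along a subsequence & Slip law with $M[P_y]$; error $o(\eps)$
& Any smooth $\Gamma$\\[3pt]
Ergodic & Slip law with $M(n)$; error $o(\eps)$ in probability
& No flat part in a non-ergodic direction\\[3pt]
Polynomially mixing & Mean error $O(\eps^{1+\gamma})$
& Any smooth $\Gamma$\\[3pt]
Periodic & Slip law with error $o(\eps)$; Darcy's law; pressure jump
& Rational normals on a set of zero area\\
\bottomrule
\end{tabular}
\caption{Results for steady flow satisfying \eqref{eq:laminar}, in two and
three dimensions. Errors refer to the velocity in $L^2(\Of)$.}
\label{tab:scope}
\end{table}

\begin{thebibliography}{99}\small
\bibitem{ADM} G.~Acosta, R.~G. Dur\'an, and M.~A. Muschietti, Solutions of
the divergence operator on John domains, \emph{Adv. Math.} 206 (2006),
373--401.
\bibitem{AM} G.~Alberti and S.~M\"uller, A new approach to variational
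problems with multiple scales, \emph{Comm. Pure Appl. Math.} 54 (2001),
761--825.
\bibitem{ALRY} H.~Ammari, H.~Lee, M.~Ruiz, and S.~Yu, Quantitative surface
approximations for Maxwell scattering in nonlocal plasmonics,
arXiv:2611.20466 (2026).
\bibitem{AKMP} S.~Armstrong, T.~Kuusi, J.-C. Mourrat, and C.~Prange,
Quantitative analysis of boundary layers in periodic homogenization,
\emph{Arch. Ration. Mech. Anal.} 226 (2017), 695--741.
\bibitem{BG} A.~Basson and D.~G\'erard-Varet, Wall laws for fluid flows at
a boundary with random roughness, \emph{Comm. Pure Appl. Math.} 61 (2008),
941--987.
\bibitem{BJ} G.~S. Beavers and D.~D. Joseph, Boundary conditions at a
naturally permeable wall, \emph{J. Fluid Mech.} 30 (1967), 197--207.
\bibitem{CGMM} T.~Carraro, C.~Goll, A.~Marciniak-Czochra, and
A.~Mikeli\'c, Effective interface conditions for the forced infiltration
of a viscous fluid into a porous medium using homogenization,
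\emph{Comput. Methods Appl. Mech. Engrg.} 292 (2015), 195--220.
\bibitem{DQ} M.~Discacciati and A.~Quarteroni, Navier--Stokes/Darcy
coupling: modeling, analysis, and numerical approximation,
\emph{Rev. Mat. Complut.} 22 (2009), 315--426.
\bibitem{Dob} S.~Dobbersch\"utz, Effective behavior of a free fluid in
contact with a flow in a curved porous medium, \emph{SIAM J. Appl. Math.}
75 (2015), 953--977.
\bibitem{ER} E.~Eggenweiler and I.~Rybak, Effective coupling conditions
for arbitrary flows in Stokes--Darcy systems, \emph{Multiscale Model.
Simul.} 19 (2021), 731--757.
\bibitem{Galdi} G.~P. Galdi, \emph{An Introduction to the Mathematical
Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{GV} D.~G\'erard-Varet, The Navier wall law at a boundary with
random roughness, \emph{Comm. Math. Phys.} 286 (2009), 81--110.
\bibitem{GM} D.~G\'erard-Varet and N.~Masmoudi, Homogenization and
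boundary layers, \emph{Acta Math.} 209 (2012), 133--178.
\bibitem{JM96} W.~J\"ager and A.~Mikeli\'c, On the boundary conditions at
the contact interface between a porous medium and a free fluid,
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 23 (1996), 403--465.
\bibitem{JM00} W.~J\"ager and A.~Mikeli\'c, On the interface boundary
condition of Beavers, Joseph, and Saffman, \emph{SIAM J. Appl. Math.} 60
(2000), 1111--1127.
\bibitem{LA} R.~Lipton and M.~Avellaneda, Darcy's law for slow viscous
flow past a stationary array of bubbles, \emph{Proc. Roy. Soc. Edinburgh
Sect. A} 114 (1990), 71--79.
\bibitem{MM} A.~Marciniak-Czochra and A.~Mikeli\'c, Effective pressure
interface law for transport phenomena between an unconfined fluid and a
porous medium using homogenization, \emph{Multiscale Model. Simul.} 10
(2012), 285--305.
\bibitem{Saffman} P.~G. Saffman, On the boundary condition at the surface
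of a porous medium, \emph{Stud. Appl. Math.} 50 (1971), 93--101.
\bibitem{SS} E.~Sandier and S.~Serfaty, From the Ginzburg--Landau model to
vortex lattice problems, \emph{Comm. Math. Phys.} 313 (2012), 635--743.
\bibitem{SPY} T.~Schreiber, M.~D. Penrose, and J.~E. Yukich, Gaussian
limits for multidimensional random sequential packing at saturation,
\emph{Comm. Math. Phys.} 272 (2007), 167--183.
\bibitem{Tartar} L.~Tartar, Incompressible fluid flow in a porous medium:
convergence of the homogenization process, appendix to
E.~Sanchez-Palencia, \emph{Non-Homogeneous Media and Vibration Theory},
Lecture Notes in Physics 127, Springer, 1980.
\bibitem{Widman} K.-O. Widman, H\"older continuity of solutions of
elliptic systems, \emph{Manuscripta Math.} 5 (1971), 299--308.
\end{thebibliography}

\end{document}
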